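\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\dbar}{\bar{d}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bN}{\bar{N}}

\begin{document}
\title{Ornstein's isomorphism theorem with rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gabor proved that aperiodic Markov chains of equal entropy are finitarily
isomorphic with coding radius tails $n^{-1/2}$, up to logarithms. For general
Bernoulli processes finitary codes need not exist, and Ornstein's theory
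provides an isomorphism without saying how far one must look in order to compute
it. We make that theory quantitative, measuring a map by the error probability
$\delta(n)$ of its best approximation of radius $n$.

We show that a finite-valued process on $\Z^d$ is a factor of an i.i.d.\ process
with polynomially decaying $\delta$ if and only if it is very weak Bernoulli at a
polynomial rate, if and only if it is \emph{isomorphic} to an i.i.d.\ process
with polynomial decay in both directions. Entropy is a complete invariant in this
class. For weak Bernoulli processes on $\Z$ we find the exponent: two processes
of equal entropy with mixing coefficients $O(n^{-\gamma})$, $0<\gamma\le1$, are
isomorphic with $\delta(n)\le n^{-\gamma/(1+\gamma)+o(1)}$ in both directions,
and $\gamma/(1+\gamma)$ is optimal for every $\gamma$.
\end{abstract}

Let $X$ be a stationary process indexed by $\Z^d$ and let $\phi(X)$ be a factor
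of it. Alphabets are finite unless stated otherwise. The \emph{approximation
error} of $\phi$ at radius $n$ is
\[
\delta_\phi(n)=\inf_f\ \Pp\big[\phi(X)_0\ne f(X_{[-n,n]^d})\big].
\]
Every factor map satisfies $\delta_\phi(n)\to0$. We call $\phi$ \emph{polynomial}
if $\delta_\phi(n)=O(n^{-\theta})$ for some $\theta>0$. A \emph{polynomial
isomorphism} is an isomorphism $\phi$ such that both $\phi$ and $\phi^{-1}$ are
polynomial. These notions are closed under composition, since
$\delta_{\psi\circ\phi}(m+n)\le\delta_\psi(m)+(2m+1)^d\delta_\phi(n)$.

If $\phi$ is finitary with coding radius $R_\phi$, then
$\delta_\phi(n)\le\Pp[R_\phi>n]$. Conversely, if $\delta_\phi(n)=O(n^{-\theta})$,
then the best approximations of radii $1,2,4,\dots$ are all correct from some
random radius $R^*$ on, and $\Pp[R^*>n]=O(n^{-\theta})$. What we give up is only
that $R^*$ be a stopping time.

Ornstein \cite{O70} proved that i.i.d.\ processes of equal entropy are
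isomorphic, and Keane and Smorodinsky \cite{KS} that the isomorphism can be
finitary. How small the coding radius can be was then studied for decades. Parry
\cite{Pa} and Schmidt \cite{Sc} ruled out finite expectation in general, and
Harvey and Peres \cite{HP} ruled out a finite moment of order $\frac12$; see
\cite{G25} for $\Z^d$. Gabor \cite{G24} matched this bound, constructing between
any two aperiodic Markov chains of equal entropy a finitary isomorphism with tails
$n^{-1/2}\log^{O(1)}n$ in both directions.

The strength of Ornstein's theory, however, is that it reaches far beyond Markov
chains. It covers all weak Bernoulli processes \cite{FO}, all factors of i.i.d.\
processes, and random fields, and it comes with an intrinsic criterion, the very
weak Bernoulli property \cite{O74,OW}. The finitary theory does not extend that
far. A weak Bernoulli process need not be a finitary factor of an i.i.d.\ process
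\cite{JR}, and the low-temperature Ising plus state is not one \cite{BS}. Even a
finitary factor of an i.i.d.\ process need not be finitarily isomorphic to one
\cite{G19}. To our knowledge, no rate of approximation was known for the
isomorphisms of the general theory.

Our first result is that the factor and isomorphism theorems, and the criterion,
all hold for polynomial maps. Write $Q_n=[0,n)^d\cap\Z^d$, and let $\cP_n$ be the
union of the cubes $nv+Q_n$ over lexicographically negative $v\in\Z^d$. For two
laws on $A^F$, let $\dbar$ be the least expected proportion of disagreements in a
coupling of them. The \emph{very weak Bernoulli rate} of $X$ is
\[
\omega_X(n)=\E\,\dbar\big(\Law(X_{Q_n}\mid X_{\cP_n}),\ \Law(X_{Q_n})\big).
\]

\begin{thm}\label{thm:poly}
For a finite-valued stationary process $X$ on $\Z^d$, the following are
equivalent.
\begin{enumerate}
\item[(i)] $X$ is a polynomial factor of an i.i.d.\ process with an arbitrary
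state space.
\item[(ii)] $\omega_X(n)=O(n^{-\gamma})$ for some $\gamma>0$.
\item[(iii)] $X$ is polynomially isomorphic to a finite-valued i.i.d.\ process.
\end{enumerate}
Any two such processes of equal entropy are polynomially isomorphic, with an
exponent that depends only on $d$ and on the exponents in (ii).
\end{thm}

In particular, a finitary factor of an i.i.d.\ process whose coding radius has
some finite moment is polynomially isomorphic to an i.i.d.\ process. Sinai's
theorem follows as well. If $X,Y$ satisfy (i) and $h(Y)\le h(X)$, then $Y$ is a
polynomial factor of $X$: apply the theorem to $X$ and the product of $Y$ with a
suitable i.i.d.\ process.

Condition (ii) is often easy to check. For the Ising plus state, the monotone
coupling argument of Ornstein and Weiss (see \cite{Ad}) gives
$\omega(n)\le n^{-d}\sum_{t\in Q_n}
(\langle\sigma_t\rangle^+_{Q_n}-\langle\sigma_t\rangle^+)$.
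At low temperature the summands decay exponentially in the distance to the
boundary, so the theorem applies.

The exponent in Theorem~\ref{thm:poly} is far from optimal. Our second result
finds the optimal exponent for weak Bernoulli processes on $\Z$. Write
$\|\cdot\|$ for total variation distance, and let
\[
\beta_X(g)=\E\,\big\|\Law(X_{[g,\infty)}\mid X_{(-\infty,0)})
-\Law(X_{[g,\infty)})\big\|.
\]

\begin{thm}\label{thm:sharp}
Let $0<\gamma\le1$, and let $X,Y$ be finite-valued stationary processes on $\Z$ of
equal entropy with $\beta_X(n),\beta_Y(n)=O(n^{-\gamma})$. There is an isomorphism
$\phi$ from $X$ to $Y$ such that, for some $C$ and all large $n$,
\[
\delta_\phi(n),\ \delta_{\phi^{-1}}(n)\ \le\
n^{-\frac{\gamma}{1+\gamma}}\exp\big(C\sqrt{\log n}\,\log\log n\big).
\]
\end{thm}

\begin{thm}\label{thm:lower}
For every $0<\gamma\le1$ there are $X,Y$ as in Theorem~\ref{thm:sharp}, with $X$
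i.i.d., such that no factor map $\phi$ from $X$ onto $Y$ satisfies
$\delta_\phi(n)=O(n^{-\theta})$ with $\theta>\frac{\gamma}{1+\gamma}$.
\end{thm}

Thus $\beta(n)=O(1/n)$ already gives the exponent $\frac12$, which cannot be
improved even among i.i.d.\ processes. This covers Gibbs measures of H\"older
potentials on mixing shifts of finite type \cite{Bo}. It also covers every factor
of an i.i.d.\ process with $\delta(n)=O(n^{-2})$ (Corollary~\ref{cor:factor}), for
instance the counterexample of \cite{G19}. For Markov chains the theorem of
\cite{G24} remains stronger, since its codes are finitary. In our generality they
cannot be (Section~\ref{sec:lower}).

\subsubsection*{Proof outline}

Following Burton and Rothstein \cite{BR,BKS}, we view an isomorphism as a joining
in which each process determines the other. We approach such a joining by
improving, in turns, the prediction of $Y$ from $X$ and the prediction of $X$ from
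$Y$. Each improvement uses Shannon's random coding. We cut $X$ into blocks and
replace the $Y$-word over a block $x$ by $c(x)$, where the dictionary $c$ is
sampled once from the conditional laws of the current joining. For fixed $c$ the
new word is a function of $X$. On average over $c$ nothing has changed inside a
block, so the earlier predictions survive. All our requirements are averages of a
few test functions, and the dictionaries are fixed only at the very end.

The coded process does not have exactly the law of $Y$, and must be repaired. For
Theorem~\ref{thm:poly} we bound the cost of the repair by the entropy and two test
functions. We have no control over where the repair takes place, so it must be
sparse enough to miss the windows of the earlier codes. The scales therefore grow
like $n\mapsto n^K$, and this is where the exponent is lost.

For Theorem~\ref{thm:sharp} consecutive scales must have ratio $n^{o(1)}$, and then
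the repairs do meet the windows of earlier codes. We therefore confine them to the
two ends of a block. At the left end we leave a gap, to forget the past. At the
right end we leave uncoded a suffix, just long enough to absorb the fluctuation of
the information. Near these places we compare an old code with an older one of
smaller radius. The probability that these two disagree depends only on the law of
the process they read, and the repair restores that law exactly. This gives a
recursion for the errors which closes for all exponents up to $\frac12$.

\subsubsection*{Organization of the paper}

Section~\ref{sec:info} contains the estimates on information and the compactness
lemma used in both constructions. Theorems~\ref{thm:poly}, \ref{thm:sharp} and
\ref{thm:lower} are proved in Sections~\ref{sec:poly}, \ref{sec:sharp} and
\ref{sec:lower}, respectively.

\section{Information and block independence}\label{sec:info}

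\subsection{Notation and standard facts}

The alphabets of $X$ and $Y$ are $A$ and $B$, and $D\ge2$ bounds their sizes.
Logarithms are natural. The notation $\tO$ hides a power of the logarithm of the
scale. Implied constants may depend on the processes, but never on a coupling of
them. Given $0<\gamma\le1$, we always write
\[
\alpha=\frac{\gamma}{1+\gamma},\qquad\text{so that}\quad
\frac\gamma2\le\alpha\le\frac12\quad\text{and}\quad\gamma(1-\alpha)=\alpha .
\]
For finite-valued random variables, $I(V)$ is minus the logarithm of the
probability of the observed value, $I(V\mid V')=I(V,V')-I(V')$, and $I(V;V')$ is
the mutual information. The function $\Psi(t)=t\log(eD/t)$ is increasing and
concave on $[0,1]$. We use the following facts.

\begin{itemize}
\item $H(X_{Q_n}\mid X_{\cP_n})=n^dh(X)$ for every stationary process \cite{Co}.
\item (Fano) If $V,V'\in A^F$ disagree on an expected proportion at most $t$ of
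the sites, then $H(V\mid V')\le|F|\Psi(t)$.
\item (Pinsker) $\dbar(\mu,\nu)\le\|\mu-\nu\|\le\sqrt{\KL(\mu\,|\,\nu)/2}$.
\item (Marton \cite{Ma}) If $\nu$ is a product measure on $A^F$, then
$\dbar(\mu,\nu)\le\sqrt{\KL(\mu\,|\,\nu)/(2|F|)}$.
\item $\dbar$ is a convex metric. For stationary processes, the limit
$\dbar(Y,Y')$ of the distances on large cubes equals $\Pp[Y_0\ne Y_0']$ under some
stationary joining.
\end{itemize}

If $h(X)=0$, then $X_{\cP_n}$ determines $X_{Q_n}$, so $\omega_X(n)$ is the
probability that two independent copies of $X_0$ differ. If this tends to zero,
$X$ is constant. We therefore assume that the entropy $h$ is positive.

\begin{lem}\label{lem:block}
Let $\rho$ be a law on $A^{Q_n}$ and let $F$ be a finite union of cubes $nv+Q_n$.
The $\dbar$-distance from $\Law(X_F)$ to the product of copies of $\rho$ is at most
$\E\,\dbar(\Law(X_{Q_n}\mid X_{\cP_n}),\rho)$. Moreover,
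\begin{equation}\label{eq:blockent}
n^dh\le H(X_{Q_n})\le n^d\big(h+\Psi(\omega_X(n))\big).
\end{equation}
\end{lem}

\begin{proof}
Visit the cubes in lexicographic order, and couple the conditional law of each,
given the earlier ones, optimally with $\rho$. The $\rho$-samples are independent.
By convexity, conditioning on only part of the past does not increase the expected
distance. This proves the first claim. For the second, couple $X_{Q_n}$ with a copy
$X'$ independent of $X_{\cP_n}$, at expected distance $\omega_X(n)$. Then
$H(X_{Q_n})-n^dh=I(X_{Q_n};X_{\cP_n})\le H(X_{Q_n}\mid X')$, and Fano's inequality
applies.
\end{proof}

\subsection{Concentration of the information}

\begin{lem}\label{lem:conc}
If $\omega_X(n)=\tO(n^{-\gamma})$ with $0<\gamma\le1$, then
$\E|I(X_{Q_n})-hn^d|=\tO(n^{d-\alpha})$.
\end{lem}

\begin{proof}
Let $V,V'\in A^F$ disagree on an expected proportion at most $t$ of the sites, and
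put
\[
\Delta=I(V)-I(V')=I(V\mid V')-I(V'\mid V).
\]
Each of the last two terms is nonnegative, has mean at most $|F|\Psi(t)$, and
exceeds $|F|\log D+s$ with probability at most $e^{-s}$. Splitting at the value
$2|F|\log D$, we see that its second moment is at most
$2|F|^2\Psi(t)\log D+8$. Hence
\begin{equation}\label{eq:delta}
\|\Delta\|_1\le2|F|\Psi(t),\qquad
\|\Delta\|_2=O\big(|F|\sqrt{\Psi(t)}+1\big).
\end{equation}

Let $s_b$ be the standard deviation of $I(X_{Q_b})$. Compare $X_{Q_{2b}}$ with $2^d$
independent copies of $X_{Q_b}$, using Lemma~\ref{lem:block} and \eqref{eq:delta}.
This gives $s_{2b}\le2^{d/2}s_b+\tO(b^{d-\gamma/2})$. As $d-\gamma/2\ge d/2$, we
obtain $s_b=\tO(b^{d-\gamma/2})$ for $b$ a power of $2$.

Given $n$, choose such a $b$ of order $n^{1-\alpha}$, and let $F$ be the union of the
cubes $bv+Q_b$ contained in $Q_n$. The nonnegative variable $I(X_{Q_n})-I(X_F)$ has
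mean $O(bn^{d-1})$. Compare $X_F$ with independent copies of $X_{Q_b}$. By
\eqref{eq:delta} and \eqref{eq:blockent},
\[
n^{-d}\,\E|I(X_{Q_n})-hn^d|
=O\Big(\frac bn+\Psi(\omega_X(b))+\Big(\frac bn\Big)^{d/2}\frac{s_b}{b^d}\Big).
\]
Both $b/n$ and $b^{-\gamma}$ have order $n^{-\alpha}$, so each term is
$\tO(n^{-\alpha})$.
\end{proof}

\begin{lem}\label{lem:distinct}
Under the same assumption, let $\ell\le T\le\ell^2$. The probability that two of the
patterns $X_{t+Q_\ell}$, $t\in Q_T$, coincide is
$(T/\ell)^d\,\tO(\ell^{-\alpha})$.
\end{lem}

\begin{proof}
Let $s=\lfloor\ell/2\rfloor$ and $\Lambda=Q_L$, where $L$ is the least multiple of
$s$ with $L\ge T+\ell$. Divide $\Lambda$ into cubes $Q^i$ of side $s$, and put
\[
G=\big|I(X_\Lambda)-h|\Lambda|\big|+\sum_i\big|I(X_{Q^i})-hs^d\big|.
\]
By Lemma~\ref{lem:conc}, $\Pp[G>hs^d/2]=(T/\ell)^d\tO(\ell^{-\alpha})$. A
configuration $x$ with $G\le hs^d/2$ satisfies, for every $i$,
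\[
\Pp[X_\Lambda=x]\le e^{-hs^d/2}\prod_{j\ne i}\Pp[X_{Q^j}=x_{Q^j}].
\]
If two patterns coincide, there are $i$ and $v\ne0$ such that $u-v\in\Lambda$ and
$x_u=x_{u-v}$ for all $u\in Q^i$. Iterating this relation shows that $i$, $v$ and the
restriction of $x$ to $\Lambda\setminus Q^i$ determine $x$. So for fixed $i,v$, such
configurations with $G\le hs^d/2$ have total probability at most $e^{-hs^d/2}$. There
are only polynomially many pairs $i,v$.
\end{proof}

We use this lemma to cut $X$ into blocks. Let $\xi$ assign independent uniform numbers
in $[0,1]$ to the patterns in $A^{Q_\ell}$, and call $\xi_t=\xi(X_{t+Q_\ell})$ the
\emph{priority} of $t$. Only the order of these numbers will matter, so there are
effectively finitely many choices of $\xi$. Given $X$, the priorities of sites with
distinct patterns are independent. Hence there is an i.i.d.\ uniform field
$(\xi_t^*)$, independent of $X$ and of all random choices other than $\xi$, that agrees
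with $(\xi_t)$ on a given cube of side $T$ outside an event of probability
$(T/\ell)^d\tO(\ell^{-\alpha})$. We call the $\xi_t^*$ \emph{ideal priorities}.

\subsection{Schemes}

A \emph{code of radius $n$} from $X$ to $Y$ is a function $f:A^{[-n,n]^d}\to B$. It
\emph{errs at $t$} if $f(X_{t+[-n,n]^d})\ne Y_t$.

\begin{defn}
A \emph{scheme} on a cube $\Lambda$ is a random choice, among finitely many
possibilities, of a coupling of $X_\Lambda$ and $Y_\Lambda$ together with a list of
codes $f_j$ of nonrandom radii $n_j$. The code $f_j$ goes from $X$ to $Y$ for odd $j$,
and from $Y$ to $X$ for even $j$. A site $t$ is \emph{admissible} for $f_j$ if
$t+[-n_j,n_j]^d\subset\Lambda$. We say that $f_j$ has \emph{error at most $e$} if at
every admissible site its probability of erring, averaged over the random choice, is at
most $e$.
\end{defn}

Note that for every value of the random choice, the two marginals must be exactly those
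of $X_\Lambda$ and $Y_\Lambda$.

\begin{lem}\label{lem:limit}
Let $(n_j)_{j\ge k_0}$ be increasing, and let $E_j>0$ satisfy $j^2E_j\to0$. Suppose that
for every $k$ there is a scheme, on a cube of side greater than $2n_k$, in which each
$f_j$, $k_0\le j\le k$, has radius $n_j$ and error at most $E_j$. Then there is an
isomorphism $\phi$ from $X$ to $Y$ with $\delta_\phi(n_j)\le2j^2E_j$ for odd $j$ and
$\delta_{\phi^{-1}}(n_j)\le2j^2E_j$ for even $j$.
\end{lem}

\begin{proof}
In the $k$th scheme, let $\epsilon_j$ be the probability that $f_j$ errs, given the
random choice, averaged over the admissible sites. Since
$\E\sum_j\epsilon_j/(j^2E_j)<2$, some choice satisfies $\epsilon_j\le2j^2E_j$ for all
$j\le k$. Fix it, and average its coupling over translations. There are finitely many
codes of each radius. So along a subsequence of $k$, each $f_j$ is eventually constant
and the averaged couplings converge weakly to a stationary joining. In this joining
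$f_j$ errs with probability at most $2j^2E_j$. These bounds tend to zero, so each
process is a function of the other, and the joining is the graph of an isomorphism.
\end{proof}

\section{Polynomial isomorphisms}\label{sec:poly}

\subsection{Polynomial factors of i.i.d.\ processes}

\begin{prop}\label{prop:vwb}
In Theorem~\ref{thm:poly}, (i) implies (ii).
\end{prop}

\begin{proof}
Let $X=\phi(Z)$ with $Z$ i.i.d.\ and $\delta_\phi(n)=O(n^{-\theta})$, $0<\theta\le1$.
Fix $n$, write $Q=Q_n$ and $\cP=\cP_n$, and put $r=\lceil\sqrt n\rceil$ and
$m=\lceil n^{\theta/(8d)}\rceil$. Applying a fine enough finite partition to each
coordinate of $Z$, we may assume that $Z$ is finite-valued and that $X_0$ is predicted
from it at radii $r$ and $m$ with errors $O(r^{-\theta})$ and $O(m^{-\theta})$. (We no
longer need $X$ to be a function of $Z$.) We have
\[
H(Z_Q)=n^dh(Z)\le n^dh(Z,X)=H(Z_Q,X_Q\mid Z_\cP,X_\cP)
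\le H(Z_Q\mid X_\cP)+H(X_Q\mid Z_Q).
\]
Therefore, using the prediction of radius $r$ away from the boundary of $Q$,
\[
I(Z_Q;X_\cP)\le H(X_Q\mid Z_Q)=n^d\,\tO(n^{-\theta/2}).
\]
By Marton's inequality, $Z_Q$ can be coupled with a copy $Z'$, independent of $X_\cP$,
at expected distance $\tO(n^{-\theta/4})$. Sample $X'$ from $Z'$ according to the
conditional law of $X_Q$ given $Z_Q$. Then $X'$ is a copy of $X_Q$ independent of
$X_\cP$. At a site at distance more than $m$ from the complement of $Q$, the words $X$
and $X'$ agree unless one of the two predictions of radius $m$ fails, or $Z$ and $Z'$
differ in its window. Thus
\[
\omega_X(n)\le O(m/n)+O(m^{-\theta})+(2m+1)^d\,\tO(n^{-\theta/4})
=O(n^{-\theta^2/(8d)}).\qedhere
\]
\end{proof}

\subsection{Finite determination by two tests}

Let $s$ divide $M$, let $W=\cP_s\cap[-M,M)^d$, and let $0<\epsilon\le\frac12$. Define
\[
q(v\mid w)=(1-\epsilon)\,\Pp[Y_{Q_s}=v\mid Y_W=w]+\epsilon|B|^{-s^d},
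\]
with an arbitrary conditional law when $w$ has probability zero. Our two tests are
\[
F_1(y)=-\log q(y_{Q_s}\mid y_W),\qquad
F_2(y)=\dbar\big(q(\cdot\mid y_W),\Law(Y_{Q_s})\big).
\]
They depend only on $y_{[-M,M]^d}$, and satisfy
$0\le F_1\le s^d\log D+\log(1/\epsilon)$ and $0\le F_2\le1$.

\begin{lem}\label{lem:fd}
We have
\[
\E F_1(Y)\le s^d\big(h(Y)+\Psi(\omega_Y(M))\big)+2\epsilon,\qquad
\E F_2(Y)\le\omega_Y(s)+\epsilon .
\]
For every stationary process $Y'$ with alphabet $B$,
\[
\dbar(Y',Y)\le\omega_Y(s)+\E F_2(Y')
+\sqrt{\big(\E F_1(Y')-s^dh(Y')\big)/2}.
\]
\end{lem}

\begin{proof}
Expand $H(Y_{Q_M})$ by the chain rule over subcubes of side $s$, in lexicographic order.
Every term is at least $H(Y_{Q_s}\mid Y_W)$. Since
$\E F_1(Y)\le H(Y_{Q_s}\mid Y_W)+2\epsilon$, the first bound follows from
\eqref{eq:blockent}. The second follows from convexity. Next,
\[
\E\,\KL\big(\Law(Y'_{Q_s}\mid Y'_{\cP_s})\ \big|\ q(\cdot\mid Y'_W)\big)
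=\E F_1(Y')-s^dh(Y').
\]
By the inequalities of Pinsker and Jensen, the last two terms of the asserted bound
therefore dominate $\E\,\dbar(\Law(Y'_{Q_s}\mid Y'_{\cP_s}),\Law(Y_{Q_s}))$. Apply
Lemma~\ref{lem:block} to both $Y'$ and $Y$ with $\rho=\Law(Y_{Q_s})$, and use the
triangle inequality.
\end{proof}

\subsection{The coding step}

\begin{prop}\label{prop:step1}
Let $X,Y$ have the same entropy $h$, with $\omega_X(n),\omega_Y(n)=O(n^{-\gamma})$,
$0<\gamma\le1$. There are an integer $K=K(\gamma,d)\ge2$ and $n_*$ with the following
property. For every $n\ge n_*$ and every stationary joining $\lambda$ of $X$ and $Y$,
there is a random choice, among finitely many possibilities, of a stationary joining
$\lambda'$ and a code $f$ of radius $n^K$ from $X$ to $Y$, such that:
\begin{enumerate}
\item[(a)] on average, $f$ errs under $\lambda'$ with probability at most $1/n$;
\item[(b)] on $[-n,n]^d$, the average of $\lambda'$ is within $1/n$ of $\lambda$ in total
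variation.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\zeta=\gamma^2/(9d)$ and
\[
N=\lceil n^{(d+2)/\zeta}\rceil,\quad \ell=N^2,\quad
s=\lceil N^{\gamma/(4d)}\rceil,\quad M=s\lceil\sqrt N/s\rceil,\quad \epsilon=1/N .
\]

\emph{Step 1: The code.} Take priorities from patterns of side $\ell$. The \emph{center}
of $t$ is the site of highest priority in $t+[-\ell,\ell]^d$, ties being broken
lexicographically. A \emph{tile} is a cube $z+Nv+Q_N$, $z,v\in\Z^d$, all of whose sites
have center $z$. Two tiles that meet have the same $z$, so distinct tiles are disjoint.

Let $\mu=\Law(X_{Q_N})$. Independently for each $x$ in its support, sample $c(x)$ from the
$\lambda$-law of $Y_{Q_N}$ given $X_{Q_N}=x$. Define $Y'_J=c(X_J)$ on each tile $J$, and
give $Y'$ a fixed letter elsewhere. For fixed $\xi$ and $c$, the process $Y'$ is the output
of a code $f$ of radius $3\ell$. We have $3\ell\le n^K$ for large $n$ if
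$K>2(d+2)/\zeta$.

\emph{Step 2: Local statistics.} With ideal priorities, all sites of $[-N,N]^d$ have the
same center with probability $1-O(N/\ell)$, and the center of $0$ is uniform in
$[-\ell,\ell]^d$. So $[-M,M]^d$ lies in a single tile with probability $1-O(M/N)$. The ideal
tile $J$ is independent of $(X,c)$, and given $J$ the pair $(X_J,c(X_J))$ has law $\lambda$
on $J$. By Lemma~\ref{lem:distinct}, the actual and ideal priorities agree on
$[-2\ell,2\ell]^d$ with probability $1-\tO(N^{-\gamma})$. Thus, outside an event of
probability
\[
\eta=\tO(N^{-\gamma/2}),
\]
the window $[-M,M]^d$ lies in a tile which is also an ideal tile. In particular, the
averaged law of $(X,Y')$ on this window is within $\eta$ of $\lambda$.

\emph{Step 3: Entropy.} Fix $\xi$ and $c$, and let $\Pi$ be the indicator process of the
lowest corners of the tiles. Then $h(\Pi)\le\Psi(N^{-d})$ and
\[
h\le h(Y')+h(\Pi)+h(X\mid Y',\Pi).
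\]
Define
\[
L(x)=-\log\Big(\frac12\,\frac{\mu(x)}{\mu(c^{-1}(c(x)))}+\frac12\,|A|^{-N^d}\Big).
\]
The sum of $e^{-L}$ over each fiber of $c$ is at most $1$. Let $\kappa_t=L(X_J)/N^d$ if $t$
lies in a tile $J$, and $\kappa_t=\log D$ otherwise; always $0\le\kappa_t\le\log(2D)$. Given
$Y'$ and $\Pi$, describe $X$ in a large cube using the weights $e^{-L}$ on the tiles inside
it and uniform weights on the other sites. Gibbs' inequality then gives
$h(X\mid Y',\Pi)\le\E\kappa_0$.

Now average over $\xi$ and $c$. Let $x\sim\mu$ be independent of $c$, and $y=c(x)$. The other
entries of the dictionary are independent of $(x,y)$. So given $(x,y)$, the mean of
$\mu(c^{-1}(y))/\mu(x)$ is at most $1+e^{I(x)-I(y)}$, where $I(y)$ is computed under the law
of $Y_{Q_N}$. By Jensen's inequality and Lemma~\ref{lem:conc},
\[
\E L(x)\le2\log2+\E|I(x)-I(y)|=\tO(N^{d-\alpha}).
\]
By Step 2, the average of $\kappa_0$ is at most $N^{-d}\E L(x)+\eta\log(2D)$. Hence the
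average of $h(Y')$ is at least $h-\tO(N^{-\gamma/2})$.

\emph{Step 4: Repair.} By Steps 2 and 3 and Lemma~\ref{lem:fd}, the average of
$\E F_1(Y')-s^dh(Y')$ is $s^d\tO(N^{-\gamma/2})=\tO(N^{-\gamma/4})$, and the average of
$\E F_2(Y')$ is at most $\omega_Y(s)+\epsilon+\eta$. So the average of $\dbar(Y',Y)$ is at most
\[
O(N^{-\gamma^2/(4d)})+\tO(N^{-\gamma/8})\le N^{-\zeta}
\]
for large $n$. For each $\xi,c$, join $Y$ optimally to $Y'$, conditionally independently of $X$
given $Y'$, and let $\lambda'$ be the law of $(X,Y)$. Then (a) holds. As $n\le M$, the distance
in (b) is at most $\eta+(2n+1)^dN^{-\zeta}$, which is at most $1/n$ for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poly}}

Let $X,Y$ have equal entropy and satisfy (ii), with a common exponent $\gamma\le1$. Take
$n_0\ge2$ large and put $n_k=n_{k-1}^K$. Start from the independent joining. At stage $k$, apply
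Proposition~\ref{prop:step1} with $n=n_{k-1}$ to each possible value of the current joining,
exchanging the roles of $X$ and $Y$ when $k$ is even. This adds a code $f_k$ of radius $n_k$ and
error at most $1/n_{k-1}$. By (b), it increases the error of each earlier code by at most
$1/n_{k-1}$. Thus $f_j$ always has error at most
\[
\sum_{k\ge j}1/n_{k-1}\le2/n_{j-1}.
\]
Let $\phi$ be given by Lemma~\ref{lem:limit}. For $j$ odd and $n_j\le n<n_{j+2}=n_{j-1}^{K^3}$,
\[
\delta_\phi(n)\le4j^2/n_{j-1}=O(n^{-1/(2K^3)}).
\]
The even indices give the same bound for $\phi^{-1}$. This proves the last assertion of the
theorem. Taking $Y$ i.i.d.\ shows that (ii) implies (iii). Clearly (iii) implies (i), and
Proposition~\ref{prop:vwb} closes the cycle.\hfill$\square$

\section{The optimal exponent for weak Bernoulli processes}\label{sec:sharp}

In this section $d=1$, and $X,Y$ are as in Theorem~\ref{thm:sharp}. Two laws on $A^{[0,n)}$ can be
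coupled so that, simultaneously for all $g$, the words agree on $[g,n)$ with the largest possible
probability. To see this, match as much mass as possible on equal words, then as much of the
remainder as possible on equal suffixes of length $n-1$, and so on. This is Goldstein's maximal
coupling \cite{Go}. It gives
\[
\omega_X(n)\le\frac1n\sum_{g<n}\beta_X(g)=\tO(n^{-\gamma}),
\]
and likewise for $Y$. So Lemmas~\ref{lem:conc} and \ref{lem:distinct} apply to both processes. For
large $N$ we write $\bN=\lceil N\log^2N\rceil$.

\subsection{Coding one block}

The following is a form of the soft covering lemma \cite{Wy,HV}.

\begin{lem}\label{lem:soft}
Let $U,V$ be finite-valued, with marginal laws $p,q$. Independently for each $u$, sample $c(u)$ from
$\Law(V\mid U=u)$, and let $c_*p$ be the image of $p$. For every $\tau>0$,
\[
\E\|c_*p-q\|\le\Pp[p(U)>\tau q(V)]+\sqrt\tau .
\]
\end{lem}

\begin{proof}
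The mass $c_*p(v)=\sum_up(u)\mathbf 1\{c(u)=v\}$ has mean $q(v)$. The part of this sum with
$p(u)\le\tau q(v)$ has variance at most
\[
\tau q(v)\sum_up(u)\Pp[V=v\mid U=u]=\tau q(v)^2 .
\]
These parts contribute at most $\sqrt\tau$ to the expected $\ell^1$-distance. The other parts have
expected total mass $\Pp[p(U)>\tau q(V)]$, and contribute at most twice that. Total variation is half
the $\ell^1$-distance.
\end{proof}

\begin{lem}\label{lem:prefix}
Let $N/2\le n\le\bN$, and let $(x,y)$ be any coupling of $X_{[1,n]}$ and $Y_{[1,n]}$. There is a prefix
$V=y_{[1,n-r]}$, where $r=r(x,y)$ is either $n$ or a power of $2$, such that
$\E r=\tO(N^{1-\alpha})$ and the following holds. If a dictionary $c$ is sampled from the conditional
laws of $V$ given $x$, then
\[
\E\big\|c_*\Law(x)-\Law(V)\big\|=\tO(N^{-\alpha}).
\]
\end{lem}

\begin{proof}
Let $r$ be the least $\rho\in\{1,2,4,\dots\}$, $\rho<n$, such that
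\[
I(y_{[1,n-\rho]})\le I(x)-4\log N,
\]
and let $r=n$ if there is none. If $\rho<n$ is a power of $2$ with $\rho h\ge8\log N$, then $r>\rho$
implies
\[
\big|I(y_{[1,n-\rho]})-(n-\rho)h\big|+|I(x)-nh|>\rho h/2 .
\]
So $\rho\,\Pp[r>\rho]=\tO(N^{1-\alpha})$ by Lemma~\ref{lem:conc}. Summing over $\rho$ gives the bound on
$\E r$, and hence $\Pp[r=n]=\tO(N^{-\alpha})$.

For a word $w$, write $\Pp[V=w]=\Pp[y_{[1,|w|]}=w]\,\pi(w)$. There are $O(\log N)$ possible lengths, so
$\Pp[\pi(V)\le N^{-2}]=O(N^{-2}\log N)$. If $r<n$ and $\pi(V)>N^{-2}$, then the probability of the
observed value of $x$ is at most $N^{-2}$ times that of the observed value of $V$. Apply
Lemma~\ref{lem:soft} with $\tau=N^{-2}$.
\end{proof}

\subsection{The coding step}

Our lists of codes will begin with two constant codes $f_{k_0-2},f_{k_0-1}$, one in each direction. They
have radius $0$ and error bound $1$, and we call them the \emph{initial} codes. All other codes have
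positive radius.

\begin{prop}\label{prop:step2}
Let $N$ be large and $11\bN\le T\le N^2$. Suppose a scheme on $[1,\bN]$ has codes $f_j$,
$k_0-2\le j<k$, of nondecreasing radii $n_j\le N$ and errors at most $e_j$. Then there is a scheme on
$[1,T]$, with the same codes and a new code $f_k$ of radius $5\bN$, such that $f_k$ has error at most
\[
\eta=(T/N)\,\tO(N^{-\alpha}),
\]
and each $f_j$, $k_0\le j<k$, has error at most
\begin{equation}\label{eq:rec}
e_j+\eta+C\,\frac{\log N}{N}\sum_{i\le j-2}n_{i+2}\,e_i .
\end{equation}
The constants depend only on $X$, $Y$ and $\gamma$.
\end{prop}

\begin{proof}
By symmetry, assume that $k$ is odd. Let $g=\lceil N^{1-\alpha}\rceil$, so that
$\beta_X(g),\beta_Y(g)=O(N^{-\alpha})$. Let $\Theta$ be the random choice in the given scheme. Given
$\Theta$, apply Lemma~\ref{lem:prefix} to the restriction of its coupling to $[1,n]$, for each
$N/2\le n\le\bN$. This gives a triple $(x,y,V)$ and a random dictionary $c_n$. Independently, choose
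priorities $\xi$ for words of length $\bN$. The random choice in the new scheme is
$(\Theta,(c_n),\xi)$, and the process $X$ is sampled independently of it.

\emph{Step 1: Blocks.} We delay the priorities, putting $\xi_t=\xi(X_{(t-3\bN,t-2\bN]})$. Call $t$ a
\emph{marker} if $\xi_t>\xi_s$ whenever $0<|s-t|\le N$. Markers are more than $N$ apart. Put $a_0=-\bN$.
Let $a_{i+1}$ be the first marker in $(a_i,a_i+\bN]$, or $a_i+\bN$ if there is none. The intervals
$(a_i,a_{i+1}]$ are the \emph{blocks}. Because of the delay, the right end of a block $(a,b]$ is
determined by $X_{(-\infty,a]}$.

If $b-a>N$, call $\Gamma=(a+g,b]$ the \emph{core} of the block, and put $n=|\Gamma|$. We write the word
$c_n(X_\Gamma)$ at the left end of $\Gamma$, and call the interval it occupies the \emph{coded prefix}.
The new code $f_k$ looks for consecutive markers $a<t\le b$ with $b-a\le\bN$. If it finds them and $t$
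lies in the corresponding coded prefix, it outputs the letter written at $t$. Otherwise it outputs a fixed
letter. This requires radius at most $5\bN$.

\emph{Step 2: The coupling.} Fix the random choice, and let $\nu$ be the law of the process $Y$. We
construct $Y$ on $(a_0,T]$ block by block, using auxiliary randomness independent of $X$. On reaching a
block $(a,b]$, let $\mathcal F$ be generated by $X_{(-\infty,a]}$ and the auxiliary randomness used so far.
Then $b$ and $Y_{(a_0,a]}$ are $\mathcal F$-measurable. Given $\mathcal F$, the future of $X$ has its usual
conditional law given $X_{(-\infty,a]}$.

If $b-a\le N$, sample $Y_{(a,b]}$ from $\nu(\cdot\mid Y_{(a_0,a]})$. Otherwise, do the following.
\begin{enumerate}
\item Extend $c_n(X_\Gamma)$ to a word $Y'$ on $\Gamma$, by sampling from the conditional law of $y$ given
$V=c_n(X_\Gamma)$.
\item Given $\mathcal F$ and $Y'$, sample $Y_\Gamma$ according to a coupling of $\Law(Y'\mid\mathcal F)$
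with $\nu(\cdot\mid Y_{(a_0,a]})$ that maximizes the probability of equality.
\item Sample $Y_{(a,a+g]}$ from its $\nu$-conditional law given $Y_{(a_0,a]}$ and $Y_\Gamma$.
\end{enumerate}
In both cases, the conditional law of $Y_{(a,b]}$ given $\mathcal F$ is $\nu(\cdot\mid Y_{(a_0,a]})$.
Consequently, for every word $w$ on $(a_0,T]$ of positive $\nu$-measure, the variables
\[
\mathbf 1\{Y=w\text{ on }(a_0,a_i\wedge T]\}\cdot\nu\big(w\mid w_{(a_0,a_i\wedge T]}\big)
\]
form a martingale in $i$. Thus $\Pp[Y_{(a_0,T]}=w]=\nu(w)$. Restricting to $[1,T]$, we have a coupling with
exactly the required marginals.

\emph{Step 3: Ideal markers.} Run the same construction with ideal priorities, and with the same auxiliary
randomness. The two runs have the same markers in $[-\bN,T+\bN]$ and produce the same $Y_{[1,T]}$, outside
an event of probability $(T/N)\tO(N^{-\alpha})$. We absorb this into $\eta$, and analyze the ideal run.

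Its marker set $\mathcal M$ is stationary, is independent of $(X,\Theta,(c_n))$, and contains a given site
with probability at most $1/N$. Given $(\mathcal M,\Theta,(c_n))$, the blocks are deterministic, and by
Step 2 both $X$ and $Y$ have their correct laws.

An interval of length $4N$ contains a marker whenever its highest priority lies in its middle half. This has
probability $\frac12$, independently for disjoint intervals. So, outside an event of probability
$O(T2^{-(\log N)^2/4})$, every interval of length $\bN$ in $[-\bN,T+\bN]$ contains a marker. We absorb this
event too. Then each block meeting $[1,T]$ lies between consecutive markers, and has a core.

Call $t\in[1,T]$ \emph{sound} if it lies in a coded prefix and $Y_\Gamma=Y'$ in its block. Given $\mathcal M$,
the pair $(X_\Gamma,c_n(X_\Gamma))$ has the law of $(x,V)$. So the expected number of sites of a block outside
its coded prefix is $g+\E r=\tO(N^{1-\alpha})$. Summing over the possible positions of $t$ in its block, and
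using the stationarity of $\mathcal M$, we find that $t$ lies outside the coded prefix with probability
$N^{-1}\tO(N^{1-\alpha})$.

Next, the extension in item 1 takes $\Law(V)$ to $\Law(y)=\Law(Y_{[1,n]})$, and cannot increase total variation
distance. The triangle inequality and Lemma~\ref{lem:prefix} therefore give
\[
\Pp[Y_\Gamma\ne Y'\mid\mathcal M]
\le\beta_X(g)+\E\big\|(c_n)_*\Law(x)-\Law(V)\big\|+\beta_Y(g)=\tO(N^{-\alpha}).
\]
Hence $t$ is sound with probability $1-\tO(N^{-\alpha})$. The new code does not err at a sound site, which
proves the bound for $f_k$.

\emph{Step 4: The old codes.} Call the sites $a$, $a+g$ and $a-2^m$, for $a\in\mathcal M$ and $1\le2^m\le\bN$,
\emph{cuts}. They depend only on $\mathcal M$, and a given site is a cut with probability $O(N^{-1}\log N)$. A
coded prefix is an interval $(a+g,b-r]$ between two cuts. So an interval that contains no cut and meets a coded
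prefix lies inside it.

Fix $j\ge k_0$ and a site $t$ admissible for $f_j$. Let $i=i(\mathcal M)$ be the largest index $i\le j$ of the
parity of $j$ for which $[t-n_i,t+n_i]$ contains no cut. If there is none, let $i$ be the initial index of that
parity. For each $i'\le j-2$ of that parity,
\begin{equation}\label{eq:cut}
\Pp[i(\mathcal M)=i']\le\Pp\big[[t-n_{i'+2},t+n_{i'+2}]\text{ contains a cut}\big]
=O\Big(\frac{n_{i'+2}\log N}{N}\Big).
\end{equation}
Condition on $\mathcal M$. If $t$ is sound and $f_j$ errs at $t$, then one of two things happens.

The first possibility is that $t$ is sound and $f_i$ errs at $t$. If $f_i$ is not initial, its window then lies
in the coded prefix, where $Y$ agrees with $c_n(X_\Gamma)$. The pair $(X_\Gamma,c_n(X_\Gamma))$ has the law of
$(x,V)$, and $V$ is a prefix of $y$. So the probability is at most that of an error of $f_i$ at an admissible
site of the old scheme, which is at most $e_i$. For an initial code the same bound holds, since $e_i=1$.

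The second possibility is that $f_i$ and $f_j$ give different outputs at $t$, which requires $i<j$. These two
codes read the same process, and given $(\mathcal M,\Theta)$ that process has its correct law. So they disagree
with the same probability as in the old scheme at a site admissible for both. That probability is at most
$e_i+e_j$.

Altogether, the conditional probability that $t$ is sound and $f_j$ errs at $t$ is at most
$e_j+2e_i\mathbf 1\{i<j\}$. Averaging with \eqref{eq:cut}, and adding the exceptional events of Step 3, we obtain
\eqref{eq:rec}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

Put $N_k=\lceil e^{k^2}\rceil$, $T_k=\bN_{k+1}$, and $n_k=5\bN_k$ for $k\ge k_0$, where $k_0$ is large. Start from
the independent coupling on $[1,\bN_{k_0}]$ with the two initial codes. For $k=k_0,k_0+1,\dots$, apply
Proposition~\ref{prop:step2} with $N=N_k$ and $T=T_k$. Its hypotheses hold if $k_0$ is large. Since
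$T_k/N_k=O(k^4e^{2k})$, the value of $\eta$ at stage $k$ is at most $\eta_k=e^{3k}N_k^{-\alpha}$.

We claim that $f_j$ always has error at most
\[
E_j=N_{k_0}\,(j!)^4\,N_j^{-\alpha}.
\]
For the initial codes this holds because $E_j\ge1$. Let $j\ge k_0$, and assume the claim for smaller indices. By
\eqref{eq:rec}, the error of $f_j$ never exceeds
\[
\sum_{k\ge j}\eta_k+C\sum_{k>j}\frac{\log N_k}{N_k}\sum_{i\le j-2}n_{i+2}E_i .
\]
The first sum is at most $2\eta_j\le E_j/2$ when $k_0$ is large. The terms $n_{i+2}E_i$ increase with $i$, and
$n_j=O(j^4N_j)$. So the second sum is
\[
O\Big(\frac{j^2}{N_{j+1}}\cdot j\cdot j^4N_j\,E_{j-2}\Big)=O(j^7e^{-2j}E_{j-2}).
\]
Since $\alpha\le\frac12$, we have $E_{j-2}=O(j^{-8}e^{2j}E_j)$. Thus the second sum is $O(E_j/j)$, with a constant
independent of $k_0$, and it is at most $E_j/2$ when $k_0$ is large. This proves the claim.

Let $\phi$ be given by Lemma~\ref{lem:limit}. If $n_j\le n<n_{j+2}$, then $j\le\sqrt{\log n}$ and
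$N_j\ge ne^{-O(j)}$. Hence
\[
2j^2E_j\le n^{-\alpha}e^{O(j\log j)}\le n^{-\alpha}\exp\big(C\sqrt{\log n}\,\log\log n\big).
\]
Odd $j$ give the bound for $\phi$, and even $j$ the bound for $\phi^{-1}$.\hfill$\square$

\begin{cor}\label{cor:factor}
Let $X=\psi(Z)$ be a finite-valued factor of an i.i.d.\ process on $\Z$ with an arbitrary state space, and suppose
$\delta_\psi(n)=O(n^{-2})$. Then $X$ is isomorphic to every finite-valued i.i.d.\ process of the same entropy, with
approximation error at most $n^{-1/2+o(1)}$ in both directions.
\end{cor}

\begin{proof}
Approximate each $X_t$, $t<0$, from $Z_{(-\infty,n)}$, and each $X_t$, $t\ge2n$, from $Z_{[n,\infty)}$. The two
approximating sequences are independent, and each is entirely correct outside an event of probability
$\sum_{m\ge n}\delta_\psi(m)$. So $\beta_X(2n)\le4\sum_{m\ge n}\delta_\psi(m)=O(1/n)$, and Theorem~\ref{thm:sharp}
applies with $\gamma=1$.
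\end{proof}

\section{Optimality}\label{sec:lower}

The next lemma adapts the argument of Harvey and Peres \cite{HP} to maps that need not be finitary.

\begin{lem}\label{lem:hp}
Let $X$ be i.i.d.\ on $\Z$, and let $Y=\phi(X)$ have the same entropy. If $\delta_\phi(n)=O(n^{-\theta})$ with
$0<\theta<1$, then $\E|I(Y_{[1,n]})-I(X_{[1,n]})|=\tO(n^{1-\theta})$.
\end{lem}

\begin{proof}
The difference $\Delta=I(Y_{[1,n]})-I(X_{[1,n]})$ is at most $I(Y_{[1,n]}\mid X_{[1,n]})$. By Fano's inequality,
\[
\E\Delta^+\le H(Y_{[1,n]}\mid X_{[1,n]})\le2\sum_{t<n}\Psi(\delta_\phi(t))=\tO(n^{1-\theta}).
\]
Also $\E\Delta=H(Y_{[1,n]})-nh\ge0$, so $\E|\Delta|\le2\E\Delta^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For $\gamma=1$, take Me\v{s}alkin's pair of i.i.d.\ processes: $X$ is uniform on four letters, and $Y$ has marginal
$(\frac12,\frac18,\frac18,\frac18,\frac18)$. Then $I(X_{[1,n]})=nh$, while $\E|I(Y_{[1,n]})-nh|$ has order $\sqrt n$.
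Lemma~\ref{lem:hp} excludes every $\theta>\frac12$.

Now let $\gamma<1$. Take i.i.d.\ nonnegative integers $(L_s)_{s\in\Z}$ with $\Pp[L_s\ge k]=\frac12k^{-1-\gamma}$ for
$k\ge1$. Call $t$ \emph{covered} if $s\le t<s+L_s$ for some $s$. Let $Y_t=0$ if $t$ is covered, and let $Y_t$ be an
independent fair sign otherwise. A site is uncovered with positive probability, so $h=h(Y)>0$. Deleting the intervals
that start before $0$ makes $Y_{[g,\infty)}$ independent of $Y_{(-\infty,0)}$, and changes it with probability
$O(g^{-\gamma})$. Hence $\beta_Y(g)=O(g^{-\gamma})$.

Put $\sigma(n)=\max_{m\le n}\E|I(Y_{[1,m]})-mh|$. We claim that, for some $c>0$ and all large $n$,
\begin{equation}\label{eq:sigma}
\sigma(n)\ge c\,n^{1-\alpha}.
\end{equation}
Let $b=\lfloor n^{1/(1+\gamma)}\rfloor$ and $\tau=100\sigma(n)+1$. For $0\le u\le n-2b$ and $b\le k<2b$, consider the
event $G_{u,k}=\{L_{u+1}=k\}$, on which $Y$ vanishes on $(u,u+k]$. For large $n$, the probabilities of these events sum
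to a number in $[\frac15,1]$. They are disjoint for equal $u$ and independent for different $u$, so at least one of them
occurs with probability greater than $\frac16$.

Call $(u,k)$ \emph{typical} if
\[
I(Y_{[1,u]})\le uh+\tau\qquad\text{and}\qquad I(Y_{(u+k,n]})\le(n-u-k)h+\tau .
\]
By Markov's inequality, this fails with probability at most $\frac1{50}$. Changing $L_{u+1}$ from $k$ to $0$ does not
affect $Y$ outside $(u,u+k]$, and $\Pp[L_{u+1}=0]=\frac12$. So given $G_{u,k}$, it fails with probability at most
$\frac1{25}$. Therefore, with probability at least $\frac16-\frac1{25}$, some $G_{u,k}$ occurs with $(u,k)$ typical. In
that case $Y_{[1,n]}$ belongs to a fixed set of at most $n^2e^{(n-b)h+2\tau}$ words.

On the other hand, $I(Y_{[1,n]})\ge nh-\tau$ with probability at least $\frac{99}{100}$. So a set of that size has
probability at most $\frac1{100}+n^2e^{3\tau-bh}$. It follows that $3\tau\ge bh-2\log n-3$, which proves
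\eqref{eq:sigma}.

Let $X$ be a finite-valued i.i.d.\ process of entropy $h$. A factor map from $X$ onto $Y$ with
$\delta_\phi(n)=O(n^{-\theta})$, $\theta<1$, would give $\sigma(n)=O(\sqrt n)+\tO(n^{1-\theta})$ by Lemma~\ref{lem:hp}. As
$1-\alpha>\frac12$, \eqref{eq:sigma} forces $\theta\le\alpha$.
\end{proof}

This process $Y$ shows two further things. First, it is a factor of an i.i.d.\ process on a countable alphabet with
approximation error $O(n^{-\gamma})$. So some loss of exponent in passing from (i) to (iii) in Theorem~\ref{thm:poly} is
unavoidable. Second, it is not a finitary factor of any i.i.d.\ process. In a finitary factor, some event of positive
probability in a bounded window would force $Y_0\ne0$, so runs of $n$ zeros would be exponentially unlikely; this is a
simple case of the obstruction of Marton and Shields \cite{MS}. Here they have probability at least
$\frac12n^{-1-\gamma}$. The construction works for every $\gamma>0$, so no polynomial mixing rate allows the isomorphisms
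of Theorem~\ref{thm:sharp} to be finitary in general.

\begin{thebibliography}{99}
\bibitem{Ad} S. Adams, F{\o}lner independence and the amenable Ising model, Ergodic Theory Dynam. Systems 12 (1992),
633--657.
\bibitem{BS} J. van den Berg and J. E. Steif, On the existence and nonexistence of finitary codings for a class of random
fields, Ann. Probab. 27 (1999), 1501--1522.
\bibitem{Bo} R. Bowen, Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms, Lecture Notes in Math. 470,
Springer, 1975.
\bibitem{BKS} R. Burton, M. Keane and J. Serafin, Residuality of dynamical morphisms, Colloq. Math. 84/85 (2000),
307--317.
\bibitem{BR} R. Burton and A. Rothstein, Isomorphism theorems in ergodic theory, unpublished report, 1977.
\bibitem{Co} J.-P. Conze, Entropie d'un groupe ab\'elien de transformations, Z. Wahrsch. Verw. Gebiete 25 (1972), 11--30.
\bibitem{FO} N. A. Friedman and D. S. Ornstein, On isomorphism of weak Bernoulli transformations, Adv. Math. 5 (1970),
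365--394.
\bibitem{G19} U. Gabor, On the failure of Ornstein theory in the finitary category, arXiv:1909.11453.
\bibitem{G24} U. Gabor, Moment-optimal finitary isomorphism for i.i.d.\ processes of equal entropy, arXiv preprint,
December 2024.
\bibitem{G25} U. Gabor, Moments of finitary factor maps between Bernoulli processes, arXiv:2509.06018.
\bibitem{Go} S. Goldstein, Maximal coupling, Z. Wahrsch. Verw. Gebiete 46 (1979), 193--204.
\bibitem{HV} T. S. Han and S. Verd\'u, Approximation theory of output statistics, IEEE Trans. Inform. Theory 39 (1993),
752--772.
\bibitem{HP} N. Harvey and Y. Peres, An invariant of finitary codes with finite expected square root coding length, Ergodic
Theory Dynam. Systems 31 (2011), 77--90.
\bibitem{JR} A. del Junco and M. Rahe, Finitary codings and weak Bernoulli partitions, Proc. Amer. Math. Soc. 75 (1979),
259--264.
\bibitem{KS} M. Keane and M. Smorodinsky, Bernoulli schemes of the same entropy are finitarily isomorphic, Ann. of Math. 109
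(1979), 397--406.
\bibitem{Ma} K. Marton, A simple proof of the blowing-up lemma, IEEE Trans. Inform. Theory 32 (1986), 445--446.
\bibitem{MS} K. Marton and P. C. Shields, The positive-divergence and blowing-up properties, Israel J. Math. 86 (1994),
331--348.
\bibitem{O70} D. S. Ornstein, Bernoulli shifts with the same entropy are isomorphic, Adv. Math. 4 (1970), 337--352.
\bibitem{O74} D. S. Ornstein, Ergodic Theory, Randomness, and Dynamical Systems, Yale Univ. Press, 1974.
\bibitem{OW} D. S. Ornstein and B. Weiss, Entropy and isomorphism theorems for actions of amenable groups, J. Analyse Math. 48
(1987), 1--141.
\bibitem{Pa} W. Parry, Finitary isomorphisms with finite expected code lengths, Bull. London Math. Soc. 11 (1979), 170--176.
\bibitem{Sc} K. Schmidt, Invariants for finitary isomorphisms with finite expected code lengths, Invent. Math. 76 (1984),
33--40.
\bibitem{Wy} A. D. Wyner, The common information of two dependent random variables, IEEE Trans. Inform. Theory 21 (1975),
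163--179.
\end{thebibliography}
\end{document}
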